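\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb R}
\def\H{\mathbb H}
\def\C{\mathcal C}
\def\dd{\mathrm d}
\def\bS{\mathbf\Sigma}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Entropy and area ratio for maps of nonzero degree]{Minimal surface entropy and average area ratio for maps of nonzero degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any smooth map of degree $d\geq1$ from a closed $3$-manifold with scalar curvature at least $-6$ to a closed hyperbolic $3$-manifold, we show that the minimal surface entropy, computed with least area in homology classes, is at most $2/d$ and that the average area ratio is at least $d$. Both equality cases are characterized. The first bound contains a theorem of Lowe and Neves. The second is a conjecture of Gromov, known before for local diffeomorphisms and near the hyperbolic metric.

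The proofs use Jacobi fields with values in Minkowski space.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound on the scalar curvature of a $3$-manifold keeps topologically nontrivial surfaces from having small area. This principle goes back to Schoen and Yau \cite{SY}, and Gromov's lectures \cite{Gr4} survey what has grown out of it.

When the model space is hyperbolic, the classical argument loses a factor of three: a totally geodesic plane is strictly stable, and the stability inequality discards that information. Lowe and Neves \cite{LN} recovered the factor, on average over all planes, by running Ricci flow with surgery. Here we recover it from the second variation itself. Planes in $\H^3$ come in a three-parameter family, the corresponding Jacobi fields assemble into a map to Minkowski space, and the energy of that map measures how stable the surfaces are. The argument needs no control on the genus, so it applies to homology classes and to arbitrary maps.

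Throughout, $(M,g)$ is a closed connected oriented Riemannian $3$-manifold, $(N,h_0)=\H^3/\Gamma$ is a closed oriented hyperbolic $3$-manifold, and $T:M\to N$ is a smooth map of degree $d\geq 1$.

\subsection{Minimal Surface Entropy}
Write $S_\varepsilon(N)$ for the homotopy classes of closed orientable $\pi_1$-injective surfaces in $N$ whose limit sets are $(1+\varepsilon)$-quasicircles. Such surfaces exist by Kahn--Markovic \cite{KM}. For small $\varepsilon$, each class $\Pi$ contains a unique minimal surface $S(\Pi)$, and its principal curvatures tend to zero uniformly with $\varepsilon$ \cite{Se,Uh}. Normalized integration over $S(\Pi)$ gives a probability measure $\mu_\Pi$ on $Gr_2(N)$. Let $S_{\varepsilon,\bar\mu}(N)$ consist of the $\Pi\in S_\varepsilon(N)$ for which $\mu_\Pi$ is within $\varepsilon$ of the Liouville measure $\bar\mu$, in a fixed metric for the weak topology.\footnote{In \cite{LN} equidistribution is required in the frame bundle. This implies equidistribution in $Gr_2(N)$, so our results cover that version too.}

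Refining a definition of Calegari--Marques--Neves \cite{CMN}, Marques and Neves \cite{MN} associated to a metric $g$ on $N$ the entropy
\begin{equation}\label{entropy}
E_{\bar\mu}(g)=\lim_{\varepsilon\to0}\limsup_{L\to\infty}\frac{\ln\#\{\Pi\in S_{\varepsilon,\bar\mu}(N):\area_g(\Pi)\leq4\pi(L-1)\}}{L\ln L},
\end{equation}
where $\area_g(\Pi)$ is the least area in the homotopy class. They showed that $E_{\bar\mu}(h_0)=2$. Extending work of Lowe \cite{Lo}, Lowe and Neves \cite[Theorem 1.1]{LN} proved that $R(g)\geq-6$ implies $E_{\bar\mu}(g)\leq2$, with equality only for hyperbolic metrics. They also showed that the equidistribution requirement cannot be dropped. Jiang and Vargas Pallete \cite{JVP} obtained versions for cusped manifolds, which we do not consider.

The definition extends to maps. Let $N_\Pi\cong S(\Pi)\times\R$ be the cover of $N$ determined by $\Pi$, and let $M_\Pi\to M$ be its pullback by $T$. The preimage of a generic surface homologous to $S(\Pi)$ in $N_\Pi$ defines a class in $H_2(M_\Pi;\mathbb Z)$. We denote by $\area_g(T^{-1}\Pi)$ the infimum of the areas of all closed oriented surfaces in this class, of any genus and possibly disconnected. Substituting $\area_g(T^{-1}\Pi)$ for $\area_g(\Pi)$ in \eqref{entropy} defines $E_{\bar\mu}(g,T)$. Homotopic surfaces are homologous, so when $M=N$
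\begin{equation}\label{compare}
E_{\bar\mu}(g)\leq E_{\bar\mu}(g,{\rm Id}).
\end{equation}

\subsection{Average Area Ratio}
Gromov's average area ratio \cite[Section 2.4.C]{Gr} measures the mean area of the preimages of totally geodesic planes, per unit of hyperbolic area. By \eqref{crofton} below, this mean is
\begin{equation}\label{ratio}
\Area_T(g/h_0)=\frac1{4\pi\vol(N)}\int_M\int_{S^2}|\dd T_x^*u|_g\,du\,dV_g(x),
\end{equation}
where $u$ runs over the unit covectors at $T(x)$. We take \eqref{ratio} as the definition.

In \cite{LN,Ji} the ratio is written as an integral over $Gr_2(N)$ of a sum over the preimages of a regular value. A change of variables turns that expression into \eqref{ratio} with $M$ replaced by the set of regular points. The two therefore agree whenever the critical set has measure zero, as it does for generic maps. A critical set of positive measure has to be counted. Indeed, consider the self-map of $(N,h_0)$ that stretches a tiny ball over a concentric ball $B$, crushes the remaining shell onto $\partial B$, and is the identity away from $B$. It has degree one, but its regular points contribute only about $1-\vol(B)/\vol(N)$.

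Gromov proved that $R(g)\geq-6$ implies $\Area_T(g/h_0)\geq d/3$, and conjectured that $d/3$ can be replaced by $d$ \cite[Remark 2.4.C$'$]{Gr}. Lowe and Neves \cite[Corollary 1.3]{LN} proved this when $T$ is a local diffeomorphism. Jiang \cite{Ji} allowed critical points when $T$ is homotopic to a covering and $g$ is $C^2$-close to the hyperbolic metric.

\subsection{Motivation}
Along normalized Ricci flow with $R\geq-6$, the area $a(t)$ of a least area surface $\Sigma$ satisfies $a'\leq-2\pi\chi(\Sigma)-a$. The proof in \cite{LN} rests on this inequality, which is useful only if the genus of $\Sigma$ is bounded from above. No such bound is available for the preimage of a surface under a map with folds, or for a minimizer in a homology class, even when $M=N$. In the second variation formula, large genus is an advantage. This suggests returning to that formula and estimating the term that Gromov's argument drops.

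\subsection{Main Theorems}

\begin{thm}\label{mse}
If $R(g)\geq-6$, then
$$E_{\bar\mu}(g,T)\leq 2/d.$$
Equality holds exactly when $T$ is homotopic to a local isometry from $(M,g)$ to $(N,h_0)$.
\end{thm}

By \eqref{compare}, the case $T={\rm Id}$ already contains \cite[Theorem 1.1]{LN}. In general nothing is assumed about the topology of $M$ or about the kernel of $T$ on $\pi_1(M)$.

The second theorem is Gromov's conjecture.

\begin{thm}\label{aar}
If $R(g)\geq-6$, then
$$\Area_T(g/h_0)\geq d.$$
Equality holds exactly when $T$ is a local isometry.
\end{thm}

Neither geometrization nor Ricci flow with surgery is used. Short-time Ricci flow enters in the equality cases only.

\subsection{Sketch of proofs}
Let $\alpha$ be the least average area of a $\Gamma$-equivariant family of surfaces $\Sigma_c$ in the pullback cover of $M$, with one surface for each plane $P_c\subset\H^3$. We show that $\Area_T(g/h_0)\geq\alpha$ and $E_{\bar\mu}(g,T)\leq2/\alpha$, so the task is to prove $\alpha\geq d$.

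Suppose for a moment that the minimizers depend smoothly on $c$. The tangent space to the space of planes is $\R^{2,1}$, so differentiating in $c$ gives a map $X:\Sigma_c\to\R^{2,1}$ with
$$\Delta X+qX=0,\qquad q=|A|^2+Ric(\nu,\nu).$$
Nested planes give nested minimizers, and this places $X$ in the future cone. Writing $X=\rho Y$ with $Y:\Sigma_c\to\H^2$, we find
$$-q=\Delta\log\rho+|\nabla\log\rho|^2+|\dd Y|^2.$$
The first term on the right averages to zero. The map $Y$ has degree $d$, so the last term averages to at least $2d$. Thus $-q$ has average at least $2d$, whereas stability alone gives zero. For topological reasons the Gauss curvature $K$ has average at most $-d$. The Gauss equation gives $-q-K\leq3$, and hence $3\alpha\geq3d$.

The minimizers need not depend smoothly on $c$, and their derivative may vanish. We therefore add a small penalty, which contributes a timelike source term to the Jacobi equation, and we differentiate almost everywhere using monotonicity.

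The estimate for $q$ is, to our knowledge, new. The other ingredients have precedents. Averaging over all planes is Gromov's idea \cite{Gr}, and the penalized minimizers are his $\mu$-bubbles \cite{Gr4}. Logarithms of positive Jacobi fields appear in \cite{FCS}. Coskunuzer \cite{Co} used nested families to prove generic uniqueness for the asymptotic Plateau problem. The bound on $K$ is a Milnor--Wood type inequality for laminations, which we prove with Thurston's smearing \cite[Chapter 6]{Th} and leafwise uniformization as in Candel \cite{Ca}. In the equality case we use the strong maximum principle along Ricci flow as in \cite{LN}, and the Ratner--Shah theorem as in \cite{CMN}.

\section{Preliminaries}

\subsection{Planes}
Let $\langle\,,\rangle$ be the Lorentz product on $\R^{3,1}$ and let $\H^3$ be the set of future vectors with $\langle p,p\rangle=-1$. Cooriented planes are parametrized by $\C=\{c:\langle c,c\rangle=1\}$. The plane $P_c$, the signed distance $\sigma_c$ to it, and the nearest point projection $\pi_c$ are given by
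$$P_c=\H^3\cap c^\perp,\qquad \sinh\sigma_c(p)=\langle p,c\rangle,\qquad \pi_c(p)=\frac{p-\langle p,c\rangle c}{\cosh\sigma_c(p)}.$$
We orient $P_c$ as the boundary of $\{\sigma_c<0\}$ and call its area form $\omega$.

Choose $e_0\in\H^3$ and let $S^2$ be the unit sphere of $e_0^\perp$. Coordinates on $\C$ and an isometry-invariant measure, independent of $e_0$, are
$$c(t,u)=\cosh t\,u+\sinh t\,e_0,\qquad d\lambda=\frac{\cosh^2t\,dt\,du}{4\pi\vol(N)},\qquad (t,u)\in\R\times S^2.$$
Note that $\sigma_{c(t,u)}(e_0)=-t$. We write $c\prec c'$ when $c'-c$ is future timelike. The vector $\partial_tc$ is future timelike, so $c(t,u)\prec c(t',u)$ for $t<t'$.

Let $\hat M\to M$ be the pullback of $\H^3\to N$ by $T$. It may be disconnected, and $\Gamma$ acts on it freely with quotient $M$. The map $T$ lifts to a proper equivariant map of degree $d$, still denoted $T:\hat M\to\H^3$. Let $\kappa$ be a Lipschitz constant for $T$ and set
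$$s_c=\sigma_c\circ T,\qquad T_c=\pi_c\circ T.$$

\subsection{Averages}
Fix $0\leq\chi_0\in C_c^\infty(\H^3)$ with $\sum_{\gamma\in\Gamma}\chi_0\circ\gamma=1$, and let $\chi=\chi_0\circ T$. For an equivariant measurable family $(\mu_c)_{c\in\C}$ of Radon measures on $\hat M$, put
$$\Av(\mu_c)=\int_\C\int_{\hat M}\chi\,d\mu_c\,d\lambda.$$
Invariance of $\lambda$ gives, for every nonnegative or integrable $\phi$ on $\C\times\hat M$,
\begin{equation}\label{unfold}
\int_\C\int\phi\,d\mu_c\,d\lambda=\Av\Big(\sum_{\gamma\in\Gamma}\phi(\gamma c,\gamma x)\,\mu_c\Big).
\end{equation}
In particular $\chi$ can be replaced by any $\phi(c,x)\geq0$ whose translates sum to one, and $\int_\C\mu_c(B)\,d\lambda\leq C(B)\Av(\mu_c)$ for compact $B$. Since the translates of $\dd\chi$ sum to zero, \eqref{unfold} also gives
\begin{equation}\label{transport}
\int_\C\int \dd\chi(Z_c)\,d\mu_c\,d\lambda=0
\end{equation}
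for every equivariant family of vector fields with $\Av(|Z_c|\mu_c)<\infty$.

Let $\mathcal S=(\mathcal S_c)$ be an equivariant measurable family of properly embedded oriented surfaces, defined for almost every $c$. For an invariant function $\phi$ we write $\Av_{\mathcal S}(\phi)=\int_\C\int_{\mathcal S_c}\chi\phi\,dA\,d\lambda$, and similarly for $2$-forms. Let $\beta$ be an invariant measurable family of $1$-forms, smooth on each $\mathcal S_c$. Integrating by parts on $\mathcal S_c$ and applying \eqref{transport}, we get
\begin{equation}\label{stokes}
\Av_{\mathcal S}(\dd\beta)=0\quad\text{whenever}\quad\Av_{\mathcal S}(|\beta|)<\infty.
\end{equation}

The set $\{(c,x):s_c(x)=0\}$ is a smooth hypersurface of $\C\times\hat M$. By Sard's theorem for its projection to $\C$, the map $T$ is transverse to almost every $P_c$. Apply the coarea formula to both projections, using at each $x$ the coordinates with $e_0=T(x)$. The result is
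\begin{equation}\label{crofton}
\Av_{\mathcal S}(1)=\Area_T(g/h_0)\quad\text{for}\quad\mathcal S_c=T^{-1}(P_c).
\end{equation}
For the identity of $(N,h_0)$ this reads $\int_\C\int_{P_c}\chi_0\,\omega\,d\lambda=1$.

\begin{lemm}\label{degree}
\begin{enumerate}
\item[(i)] If $E\subset\hat M$ is a smooth domain with $\{s_c<-b\}\subset E\subset\{s_c<b\}$ for some $b$, then $T_c:\partial E\to P_c$ is proper of degree $d$.
\item[(ii)] If $\Av_{\mathcal S}(1)<\infty$ and $T_c:\mathcal S_c\to P_c$ is proper of degree $d$ for almost every $c$, then $\Av_{\mathcal S}(T_c^*\omega)=d$.
\end{enumerate}
\end{lemm}
\begin{proof}
In (i), properness follows from that of $T$. Let $\xi$ be a compactly supported $2$-form on $P_c$, and let $\eta:\R\to\R$ be smooth, equal to $0$ below $b$ and to $1$ above $b+1$. Stokes' theorem on $\hat M\setminus E$, applied to $(1-\eta(s_c))T_c^*\xi$, gives
$$\int_{\partial E}T_c^*\xi=\int_{\hat M}T^*\big(\dd(\eta\circ\sigma_c)\wedge\pi_c^*\xi\big)=d\int_{P_c}\xi.$$
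For (ii), replace $\chi$ by $\chi_0\circ T_c$ and use $\int_{\mathcal S_c}T_c^*(\chi_0\omega)=d\int_{P_c}\chi_0\omega$.
\end{proof}

\section{Invariant families and minimizers}

No curvature assumption is made in this section.

\subsection{Invariant families}
Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=1$ on $(-\infty,-1]$ and $\zeta(t)+\zeta(-t)=1$, and set $z_c=\zeta(s_c)$. A \emph{family} is a $\Gamma$-invariant measurable function $f:\C\times\hat M\to[0,1]$. We write $f_c=f(c,\cdot)$ and identify sets with their indicator functions. Define
$$\mathbf A(f)=\Av(|Df_c|),\qquad \mathbf V(f)=\Av(|f_c-z_c|\,dV),$$
where $|Df_c|$ is the total variation measure, and
$$\alpha=\alpha(g,T)=\inf\{\mathbf A(f):\mathbf V(f)<\infty\}.$$
The planes meeting a compact set form a compact subset of $\C$, so $\Av(1_{\{|s_c|\leq k\}}dV)$ is finite for every $k$. Testing with the sets $\{s_c<0\}$ and using \eqref{crofton}, we obtain
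\begin{equation}\label{alpha.area}
\alpha(g,T)\leq\Area_T(g/h_0).
\end{equation}

For $0<\tau\leq1$, let $\alpha_\tau$ be the infimum over all families of
$$\mathbf F_\tau(f)=\mathbf A(f)+\tau\Av\big((s_c^+f_c+s_c^-(1-f_c))\,dV\big),$$
where $s_c^\pm=\max(\pm s_c,0)$.

\begin{lemm}\label{existence}
The infimum $\alpha_\tau$ is attained by a family of sets, and $\alpha_\tau$ decreases to $\alpha$ as $\tau\to0$.
\end{lemm}
\begin{proof}
A minimizing sequence has a weak-$*$ convergent subsequence in $L^\infty$. By Mazur's lemma, suitable convex combinations converge in $L^1_{\rm loc}(\hat M)$ for almost every $c$. Convexity, lower semicontinuity of total variation, and Fatou's lemma show that the limit $f$ is a minimizer. The coarea formula gives $\mathbf F_\tau(f)=\int_0^1\mathbf F_\tau(\{f>r\})\,dr$, so some superlevel set is also a minimizer.

Finiteness of $\mathbf F_\tau$ implies that of $\mathbf V$, so $\alpha_\tau\geq\alpha$. Conversely, let $\mathbf V(f)<\infty$ and $k\geq1$. Take a compactly supported $\eta:\R\to[0,1]$ with $\eta=1$ on $[-k,k]$ and $|\eta'|\leq1/k$, and set $f'_c=z_c+\eta(s_c)(f_c-z_c)$. The penalty term is finite for $f'$. Since $\nabla z_c=0$ where $\eta(s_c)\neq1$, we have $\mathbf A(f')\leq\mathbf A(f)+\kappa\mathbf V(f)/k$. Let $\tau\to0$ and then $k\to\infty$.
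\end{proof}

\subsection{Minimizers}
For $c\in\C$ and $0\leq\tau\leq1$, a set $E\subset\hat M$ of locally finite perimeter is a \emph{$(c,\tau)$-minimizer} if no compactly supported modification decreases $\Per(E)+\tau\int_Es_c$. Its complement is then a $(-c,\tau)$-minimizer. We use two facts from the regularity theory in dimension three (see \cite[Part III]{Ma} and \cite{Mo}).
\begin{itemize}
\item Up to a null set, $E$ is open with smooth properly embedded boundary. The mean curvature with respect to the outer normal $\nu$ is $H=-\tau s_c$.
\item If $E_j$ are $(c_j,\tau_j)$-minimizers and $(c_j,\tau_j)\to(c,\tau)$, then a subsequence converges in $L^1_{\rm loc}$ to a $(c,\tau)$-minimizer. The boundaries converge smoothly, with multiplicity one, on compact sets.
\end{itemize}
Fix $r_0\leq1/\kappa$ smaller than half the injectivity radius of $M$.

\begin{lemm}\label{confine}
There are constants $v_0>0$, independent of $\tau$, and $b_\tau$ such that every $(c,\tau)$-minimizer $E$ with $\tau>0$ satisfies
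\begin{enumerate}
\item[(i)] $\vol(E\cap B_{r_0}(x))\geq v_0$ if $x\in E$ and $s_c(x)\geq1$;
\item[(ii)] $\{s_c<-b_\tau\}\subset E\subset\{s_c<b_\tau\}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Take $x$ as in (i) and let $v(r)=\vol(E\cap B_r(x))$. Comparison with $E\setminus B_r(x)$ gives, for almost every $r<r_0$,
$$\Per(E;B_r(x))+\tau(s_c(x)-1)v(r)\leq v'(r).$$
The isoperimetric inequality then yields $v^{2/3}\leq Cv'$, so $v(r_0/2)\geq v_0$. As $v'\leq C$, we also get $\tau(s_c(x)-1)v_0\leq C$. The other inclusion follows by passing to the complement.
\end{proof}

For fixed $\tau>0$ the surfaces $\partial E$ have \emph{uniformly bounded geometry}: the second fundamental form and its derivatives, the inverse of the injectivity radius, and the area inside unit balls of $\hat M$ are bounded independently of $c$ and $E$. To see this, translate a given point of $\partial E$ into a fixed compact set. By (ii) this puts $c$ in a fixed compact set, and the compactness statement applies.

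\begin{lemm}\label{order}
Let $\tau>0$ and $c\prec c'$. Every $(c,\tau)$-minimizer $E$ is contained in every $(c',\tau)$-minimizer $E'$.
\end{lemm}
\begin{proof}
The function $\sinh s_c-\sinh s_{c'}=-\langle T,c'-c\rangle$ is positive and proper on $\hat M$. It is at most $2\sinh b_\tau$ on $E\setminus E'$, so this set is relatively compact. We may therefore compare $E$ with $E\cap E'$, and $E'$ with $E\cup E'$. Adding the two inequalities and using submodularity of the perimeter gives $\int_{E\setminus E'}(s_c-s_{c'})\leq0$. The integrand is positive.
\end{proof}

\begin{lemm}\label{local}
If a family of sets $f$ attains $\alpha_\tau$, then $f_c$ is a $(c,\tau)$-minimizer for almost every $c$.
\end{lemm}
\begin{proof}
Let $\eta,\psi:\hat M\to[0,1]$ be smooth, with $\eta$ compactly supported, and let $B\subset\C$ be a bounded Borel set. Put $\eta_\gamma(c,x)=1_B(\gamma c)\eta(\gamma x)$ and $\psi_\gamma=\psi\circ\gamma$. For small $t>0$ we have $t\sum_\gamma\eta_\gamma\leq1$, so $f'=f+t\sum_\gamma\eta_\gamma(\psi_\gamma-f)$ is a family, and
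$$|Df_c'|\leq\Big(1-t\sum_\gamma\eta_\gamma\Big)|Df_c|+t\sum_\gamma\big(\eta_\gamma|\nabla\psi_\gamma|+|\nabla\eta_\gamma||\psi_\gamma-f_c|\big)dV.$$
Insert this in $\mathbf F_\tau(f)\leq\mathbf F_\tau(f')$ and apply \eqref{unfold}. As $B$ is arbitrary, for almost every $c$
$$\int\eta\,|Df_c|\leq\int\big(\eta|\nabla\psi|+|\nabla\eta||\psi-f_c|+\tau\eta s_c(\psi-f_c)\big)dV.$$
By separability, the exceptional set can be chosen independently of $\eta$ and $\psi$. Given a competitor $E'$ that differs from $f_c$ within a compact set, take $\eta=1$ near that set and let $\psi\to1_{E'}$ in $L^1_{\rm loc}$ with $\int\eta|\nabla\psi|\to\int\eta|D1_{E'}|$. The term with $\nabla\eta$ tends to zero, and what remains is the required inequality.
\end{proof}

By compactness it follows that $(c,\tau)$-minimizers exist for every $c$. On the boundary of a minimizer, the linearization of $H+\tau s_c$ under normal variations is
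$$\mathcal J=-\Delta-q+\tau\,\partial_\nu s_c,\qquad q=|A|^2+Ric(\nu,\nu).$$

\begin{prop}\label{generic}
For each $\tau>0$ there is a $\Gamma$-invariant Borel set $\C_\tau\subset\C$ of full measure such that, for $c\in\C_\tau$,
\begin{enumerate}
\item[(i)] there is exactly one $(c,\tau)$-minimizer $\Omega_c$;
\item[(ii)] on $\Sigma_c=\partial\Omega_c$ there is a smooth $\phi>0$ with $\mathcal J\phi=-\tau\langle T_c,v\rangle$ for some future timelike vector $v$.
\end{enumerate}
\end{prop}
\begin{proof}
Both properties are $\Gamma$-invariant and $\Gamma$ is countable, so it suffices to prove them almost everywhere. Fix a positive continuous $\psi\in L^1(\hat M)$ and let $m(c)$ be the maximum of $\int_E\psi$ over $(c,\tau)$-minimizers. By compactness $m$ is upper semicontinuous. By Lemma \ref{order} the function $t\mapsto m(c(t,u))$ is nondecreasing, so it is differentiable at almost every $(t,u)$.

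Let $c=c(t,u)$ be such a point, let $c_\delta=c(t+\delta,u)$, and let $E_\delta$ realize $m(c_\delta)$. For $\delta>0$, every $(c,\tau)$-minimizer lies between $E_{-\delta}$ and $E_\delta$, and
\begin{equation}\label{slow}
\int_{E_\delta\setminus E_{-\delta}}\psi=O(\delta).
\end{equation}
This proves (i).

By uniqueness and compactness, over each compact part of $\Sigma_c$ the surface $\partial E_\delta$ is, for small $\delta>0$, the normal graph of a function $u_\delta\geq0$ that tends smoothly to zero. By \eqref{slow}, $u_\delta/\delta$ is locally bounded in $L^1$. Subtracting the mean curvature equations of the two surfaces gives
$$\mathcal J_\delta u_\delta=\tau(s_c-s_{c_\delta}),$$
where the linear elliptic operators $\mathcal J_\delta$ converge smoothly to $\mathcal J$ on compact sets. By interior estimates, a subsequence of $u_\delta/\delta$ converges smoothly on compact sets to some $\phi\geq0$. The vector $v=\partial_tc$ is orthogonal to $c$, so $\partial_ts_c=\langle T,v\rangle/\cosh s_c=\langle T_c,v\rangle$. Hence $\mathcal J\phi=-\tau\langle T_c,v\rangle>0$. At a zero of $\phi$ we would have $\mathcal J\phi\leq0$, so $\phi>0$.
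\end{proof}

Uniqueness implies that $\Sigma_c$ is equivariant and depends continuously on $c\in\C_\tau$, for smooth convergence on compact sets. We denote this family of surfaces by $\bS$, and regard it also as a Borel subset of $\C\times\hat M$. By Lemma \ref{local}, the family $\Omega=(\Omega_c)$ attains $\alpha_\tau$, and so
\begin{equation}\label{area.sigma}
\Av_{\bS}(1)=\mathbf A(\Omega)\leq\alpha_\tau.
\end{equation}

Let $\Sigma_c^h$ be the union of the components of $\Sigma_c$ that are conformally covered by the disc, and let $\bS^h$ be the resulting family. Proposition \ref{milnor.wood} shows that $\bS^h$ is Borel, that $T_c$ has degree $d$ on $\Sigma_c^h$, and that the Gauss curvature satisfies
\begin{equation}\label{gauss.bound}
\Av_{\bS^h}(K)\leq-d.
\end{equation}

\section{Proof of Theorem \ref{mse}: Part I}

\begin{thm}\label{main}
If $R(g)\geq-6$, then $\alpha(g,T)\geq d$. If $\alpha(g,T)=d$, then $T$ is homotopic to a local isometry.
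\end{thm}

The central step is the following estimate, which holds for every metric.

\begin{prop}\label{jacobi}
For $\mathcal S=\bS$ and for $\mathcal S=\bS^h$,
$$\Av_{\mathcal S}\big(|A|^2+Ric(\nu,\nu)\big)\leq-2d+\tau\kappa\Av_{\mathcal S}(1).$$
\end{prop}
\begin{proof}
We first construct an equivariant solution $X:\Sigma_c\to c^\perp$ of
\begin{equation}\label{vector}
\mathcal JX=\tau T_c.
\end{equation}
Fix $c\in\C_\tau$ and let $\phi$ be given by Proposition \ref{generic}. Since $\phi>0$ and $\mathcal J\phi>0$, the operator $\mathcal J$ obeys the maximum principle on every smooth compact domain of $\Sigma_c$, closed components included. The Dirichlet problem on such a domain is therefore uniquely solvable. Exhaust $\Sigma_c$ by such domains and let $X_k$ solve \eqref{vector} on the $k$-th one with zero boundary values.

For every nonzero future causal vector $v'$, the function $-\langle T_c,v'\rangle$ is positive and at most a constant multiple of $\mathcal J\phi$. Hence $-\langle X_k,v'\rangle$ is positive in the interior, nondecreasing in $k$, and at most a constant multiple of $\phi$. Thus $X_k$ converges smoothly on compact sets to a solution $X$ of \eqref{vector}. We have $-\langle X,v'\rangle>0$ for all such $v'$, so $X$ is future timelike.

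By the maximum principle, on each component $-\langle X,v'\rangle$ is the least nonnegative solution of $\mathcal J u=-\tau\langle T_c,v'\rangle$. This characterization shows that $X$ does not depend on any choice, so it is equivariant. It also shows that $-\langle X,v'\rangle$ is lower semicontinuous on $\bS$. Indeed, suppose its values stay bounded along $(c_j,x_j)\to(c,x)$. By the Harnack inequality a subsequence of these functions converges to a nonnegative solution on the component of $\Sigma_c$ through $x$, and that solution is no smaller than the least one. Consequently $X$ and its derivatives along $\Sigma_c$ are Borel.

Write $X=\rho Y$ with $\rho>0$ and $Y:\Sigma_c\to P_c$. From $\langle Y,Y\rangle=-1$ we get $\langle\Delta X,Y\rangle=-\Delta\rho-\rho|\dd Y|^2$, where $|\dd Y|$ is the Hilbert--Schmidt norm. Pairing \eqref{vector} with $Y$ gives
$$\Delta\rho+\rho|\dd Y|^2+(q-\tau\partial_\nu s_c)\rho=\tau\langle T_c,Y\rangle<0.$$
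Since $|\nabla s_c|\leq\kappa$, it follows that
\begin{equation}\label{key}
\Delta\log\rho+|\nabla\log\rho|^2+|\dd Y|^2\leq-q+\tau\kappa.
\end{equation}

Multiply \eqref{key} by $\eta^2$, where $\eta\in C_c^\infty(\hat M)$ equals one on the support of $\chi$, and integrate by parts on $\mathcal S_c$. Because $q$ is bounded,
$$\int_{\mathcal S_c}\eta^2\big(|\nabla\log\rho|^2+|\dd Y|^2\big)\leq C\area(\mathcal S_c\cap\operatorname{supp}\eta).$$
The right side is integrable in $c$, so $|\nabla\log\rho|^2$ and $|\dd Y|^2$ have finite averages. In particular \eqref{stokes} gives $\Av_{\mathcal S}(\Delta\log\rho)=0$.

It remains to bound the energy of $Y$ from below. Let $G:[0,1]\times\Sigma_c\to P_c$ be the geodesic homotopy from $T_c$ to $Y$, and let $\beta=\int_0^1\iota_{\partial_t}G^*\omega\,dt$. This $1$-form is invariant and $\dd\beta=Y^*\omega-T_c^*\omega$. Along a geodesic of length $\ell$ in $\H^2$, a Jacobi field whose normal components at the ends are $a_0$ and $a_1$ has normal component of integral $(a_0+a_1)\tanh(\ell/2)$. Hence $|\beta|\leq\kappa+|\dd Y|$, however far $Y$ is from $T_c$. By \eqref{stokes} and Lemma \ref{degree},
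$$\Av_{\mathcal S}(|\dd Y|^2)\geq2\Av_{\mathcal S}(Y^*\omega)=2\Av_{\mathcal S}(T_c^*\omega)=2d.$$
Averaging \eqref{key} finishes the proof.
\end{proof}

\subsection{Proof of inequality}
The Gauss equation reads
$$2q=R(g)-2K+|A|^2+H^2.$$
Average over $\bS^h$ and apply Proposition \ref{jacobi} and \eqref{gauss.bound}. We obtain
\begin{equation}\label{master}
6d+\Av_{\bS^h}(|A|^2)\leq\Av_{\bS^h}\big(2\tau\kappa-R(g)\big).
\end{equation}
If $R(g)\geq-6a$ with $a>0$, then by \eqref{area.sigma} the right side is at most $(6a+2\tau\kappa)\alpha_\tau$. Letting $\tau\to0$ gives
\begin{equation}\label{scaled}
a\,\alpha(g,T)\geq d.
\end{equation}
The case $a=1$ is the inequality in Theorem \ref{main}.

\subsection{Proof of rigidity}
Assume that $R(g)\geq-6$ and $\alpha(g,T)=d$.

\begin{lemm}\label{hyperbolic}
The metric $g$ is hyperbolic.
\end{lemm}
\begin{proof}
Let $(g_t)_{0\leq t\leq t_0}$ solve $\partial_tg_t=-2Ric(g_t)-4g_t$ with $g_0=g$, and take $\kappa$ valid for all these metrics. Along the flow
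\begin{equation}\label{evolution}
(\partial_t-\Delta)(R+6)=2|Ric+2g_t|^2-4(R+6),
\end{equation}
so $R(g_t)\geq-6$. The volume form is therefore nonincreasing, and the area form of a fixed surface changes at the rate $Ric(\nu,\nu)-R-4\leq q+2$.

Let $\alpha_\tau(t)$ denote $\alpha_\tau$ for the metric $g_t$. It is a Lipschitz function of $t$. At a time of differentiability, use the minimizing family for that time as a competitor at later times. Proposition \ref{jacobi} and \eqref{area.sigma} give
$$\alpha_\tau'(t)\leq\Av_{\bS}(q+2)\leq(2+\tau\kappa)\alpha_\tau(t)-2d.$$
Integrating and letting $\tau\to0$, we find
$$\alpha(g_{t_0},T)-d\leq e^{2t_0}(\alpha(g,T)-d)=0.$$
By \eqref{scaled}, $R(g_{t_0})$ must equal $-6$ somewhere. The strong maximum principle for \eqref{evolution} then forces $R\equiv-6$ and $Ric=-2g_t$ for all $t\in[0,t_0]$.
\end{proof}

We now let $\tau\to0$, and write $\Omega^\tau$ for the minimizing family.

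\begin{lemm}\label{uniform}
The constant $b_\tau$ in Lemma \ref{confine} can be taken to be a constant $b$ independent of $\tau$.
\end{lemm}
\begin{proof}
We have $\mathbf A(\Omega^\tau)\leq\alpha_1$, so Lemma \ref{isoperimetric} bounds $\mathbf V(\Omega^\tau)$ independently of $\tau$. Let $E$ be a $(c,\tau)$-minimizer and let $x\in E$ with $r=s_c(x)>2$. Set
$$W=\{c'\in\C:\ c\prec c',\ s_{c'}(x)\geq2\}.$$
For almost every $c'\in W$, the set $\Omega^\tau_{c'}$ contains $E$ and $z_{c'}$ vanishes on $B_{r_0}(x)$. This ball is disjoint from its translates, so Lemma \ref{confine}(i) and \eqref{unfold} give $v_0\lambda(W)\leq\mathbf V(\Omega^\tau)$.

Choose $e_0=T(x)$, so that $c=c(-r,u_0)$ for some $u_0$. The plane $c'=c(-t,u)$ lies in $W$ exactly when $2\leq t<r$ and $\langle c,c'\rangle>1$. The last condition is
$$1-\langle u,u_0\rangle<\frac{\cosh(r-t)-1}{\cosh r\cosh t}.$$
Therefore
$$\lambda(W)=\frac1{2\vol(N)}\int_2^r\frac{(\cosh(r-t)-1)\cosh t}{\cosh r}\,dt.$$
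As $r\to\infty$ the integrand tends to $e^{-t}\cosh t\geq1/2$, so $\lambda(W)\to\infty$ by Fatou's lemma. Hence $r$ is bounded. The same argument applies to the complement of $E$.
\end{proof}

Since $\Av_{\bS^h}(1)\leq\Av_{\bS}(1)\leq\alpha_\tau\to d$, inequality \eqref{master} shows that
$$\Av_{\bS^h}(|A|^2)\to0\quad\text{and}\quad\Av_{\bS}(1)-\Av_{\bS^h}(1)\to0.$$
Hence $\Av_{\bS}(\min(|A|^2,1))\to0$. Choose $\tau_j\to0$ along which these averages are summable. For almost every $c$, the integral of $\min(|A|^2,1)$ over $\partial\Omega_c^{\tau_j}\cap B$ then tends to zero for every compact $B$.

For such $c$, a subsequence of $\Omega_c^{\tau_j}$ converges to a domain with embedded totally geodesic boundary. By Lemmas \ref{uniform} and \ref{degree}(i), this boundary lies in $\{|s_c|\leq b\}$ and has degree $d\neq0$ over $P_c$. It therefore has a noncompact component $Q_c$. The set $T(Q_c)$ accumulates at infinity, and only on the circle bounding $P_c$. The circles through a given point form a null set, so there are uncountably many distinct surfaces $Q_c$.

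The hyperbolic manifold $M$ contains only countably many closed immersed totally geodesic surfaces, and each has countably many lifts to $\hat M$. Thus some $Q_c$ does not cover a closed surface in $M$. By the theorem of Ratner \cite{Ra} and Shah \cite{Sh}, a complete totally geodesic surface immersed in a closed hyperbolic $3$-manifold either covers a closed surface or has dense tangent planes. So the tangent planes of this $Q_c$ project to a dense subset of $Gr_2(M)$.

Suppose that $\gamma\neq1$ lies in the kernel of $T_*:\pi_1(M)\to\Gamma$. The planes $Q$ in the universal cover of $M$ that cross $\gamma Q$ transversely form a nonempty open set. By density, one of them projects onto a $\Gamma$-translate of $Q_c$ in $\hat M$. But $Q$ and $\gamma Q$ have the same projection to $\hat M$, which contradicts the embeddedness of $Q_c$.

Hence $T_*$ is injective. Its image has finite index because $d\neq0$, so $T$ lifts to a homotopy equivalence onto a finite cover of $N$. By Mostow rigidity, $T$ is homotopic to a local isometry. This proves Theorem \ref{main}.\qed

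\section{Proof of Theorem \ref{mse}: Part II}

We now pass from closed surfaces to families. Let $\mathcal D$ be the space of cooriented complete minimal discs in $\H^3$ with principal curvatures in $[-\frac12,\frac12]$, with the topology of smooth convergence on compact sets. Such a disc $D$ is properly embedded, and its normal exponential map $D\times\R\to\H^3$ is a diffeomorphism \cite{Ep,Uh}. The signed distance $\sigma_D$ is thus smooth and depends continuously on $D$. The discs meeting a given compact set form a compact subset of $\mathcal D$. We regard $\C$ as a closed subset of $\mathcal D$ and put $z_D=\zeta(\sigma_D\circ T)$.

\begin{prop}\label{closed}
For every metric $g$ and every sequence $\Pi_m\in S_{1/m,\bar\mu}(N)$,
$$\liminf_{m\to\infty}\frac{\area_g(T^{-1}\Pi_m)}{\area_{h_0}(\Pi_m)}\geq\alpha(g,T).$$
\end{prop}
\begin{proof}
We may assume that the ratios converge to a finite number $a$. Write $a_m=\area_{h_0}(\Pi_m)$ and $S(\Pi_m)=D_m/G_m$, with $G_m<\Gamma$ and, for large $m$, $D_m\in\mathcal D$. Then $M_{\Pi_m}=\hat M/G_m$.

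As a current, a surface in the homology class defining $\area_g(T^{-1}\Pi_m)$ is the boundary of an integer-valued $BV$ function on $M_{\Pi_m}$ that equals $z_{D_m}$ outside a compact set. Truncating to $[0,1]$ does not increase total variation. We thus obtain $G_m$-invariant functions $f_m:\hat M\to[0,1]$ such that $f_m-z_{D_m}$ has compact support in $M_{\Pi_m}$ and
$$\int_{M_{\Pi_m}}|Df_m|\leq(a+o(1))\,a_m.$$

Let $\mathcal B$ be the compact metrizable space of measurable functions $\hat M\to[0,1]$ with the weak-$*$ topology. Writing $-D$ for $D$ with the opposite coorientation, define $\Gamma$-invariant measures on $\mathcal D\times\mathcal B$ by
$$\Lambda_m=\frac1{2a_m}\sum_{\gamma\in\Gamma/G_m}\big(\delta_{\gamma(D_m,f_m)}+\delta_{\gamma(-D_m,1-f_m)}\big).$$
Let $n_D$ be the unit normal of $D$. The convergence $\mu_{\Pi_m}\to\bar\mu$ says that, for $\psi\in C_c(T^1\H^3)$,
\begin{equation}\label{equi}
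\int\Big(\int_D\psi(n_D)\,dA\Big)d\Lambda_m\to\int_\C\int_{P_c}\psi(n_{P_c})\,dA\,d\lambda.
\end{equation}
In particular the $\Lambda_m$ are uniformly bounded on compact sets, and a subsequence converges vaguely to an invariant measure $\Lambda$. The principal curvatures of $D_m$ tend to zero, so $\Lambda$ is supported on $\C\times\mathcal B$. Every function in $C_c(\C)$ has the form $c\mapsto\int_{P_c}\psi(n_{P_c})\,dA$, so by \eqref{equi} the first marginal of $\Lambda$ is $\lambda$.

The functions
$$\Phi(D,f)=\int\chi\,|Df|,\qquad\Psi(D,f)=\int\chi\,|f-z_D|\,dV$$
are nonnegative, lower semicontinuous, and convex in $f$. Summing over $\Gamma/G_m$ gives
$$\int\Phi\,d\Lambda_m=\frac1{a_m}\int_{M_{\Pi_m}}|Df_m|\leq a+o(1).$$
The vector field $Z_{D_m}$ of Lemma \ref{isoperimetric} descends to $M_{\Pi_m}$, and the divergence theorem gives
\begin{align*}
\int\Psi\,d\Lambda_m&=\frac1{a_m}\int_{M_{\Pi_m}}|f_m-z_{D_m}|\,dV\\
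&\leq C_0\int\Big(\Phi+\int\chi|\nabla z_D|\,dV\Big)d\Lambda_m.
\end{align*}
This is bounded in $m$, because $D\mapsto\int\chi|\nabla z_D|\,dV$ is continuous with compact support. Hence $\int\Phi\,d\Lambda\leq a$ and $\int\Psi\,d\Lambda<\infty$.

Disintegrate $\Lambda$ over $\lambda$ and let $\bar f_c\in\mathcal B$ be the barycenter of the conditional measure at $c$. Then $\bar f$ is a family. By Jensen's inequality $\mathbf A(\bar f)\leq a$ and $\mathbf V(\bar f)<\infty$, so $\alpha\leq a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mse}]
Let $0<a<\alpha(g,T)$. By Proposition \ref{closed}, for all small $\varepsilon$ every $\Pi\in S_{\varepsilon,\bar\mu}(N)$ satisfies $\area_g(T^{-1}\Pi)\geq a\area_{h_0}(\Pi)$. Rescaling $L$ in \eqref{entropy} gives $E_{\bar\mu}(g,T)\leq E_{\bar\mu}(h_0)/a=2/a$. Together with Theorem \ref{main}, this shows
$$E_{\bar\mu}(g,T)\leq\frac2{\alpha(g,T)}\leq\frac2d.$$
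If equality holds, then $\alpha(g,T)=d$ and $T$ is homotopic to a local isometry.

Conversely, $\area_g(T^{-1}\Pi)$ depends only on the homotopy class of $T$. For a local isometry it is at most $d\area_{h_0}(\Pi)$, so $E_{\bar\mu}(g,T)\geq2/d$.
\end{proof}

\section{Proof of Theorem \ref{aar}}

\subsection{Proof of inequality}
By \eqref{alpha.area} and Theorem \ref{main},
$$\Area_T(g/h_0)\geq\alpha(g,T)\geq d.$$
For a local isometry, \eqref{ratio} gives $\Area_T(g/h_0)=\vol(M)/\vol(N)=d$.

\subsection{Proof of rigidity}
Suppose that $\Area_T(g/h_0)=d$. Then $\alpha(g,T)=d$, so $T$ is homotopic to a local isometry $I$. Lifting the homotopy gives an equivariant map $I:\hat M\to\H^3$ at bounded distance from $T$. It is an isometry on each component of $\hat M$.

Let $\mathcal S_c=T^{-1}(P_c)$, which for almost every $c$ is the smooth boundary of $\{s_c<0\}$. Lemma \ref{degree} applies to these domains with $I$ in place of $T$. The Jacobian of $\pi_c\circ I$ on any $2$-plane is at most $\cosh^{-2}(\sigma_c\circ I)$. Using \eqref{crofton},
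$$d=\Av_{\mathcal S}\big((\pi_c\circ I)^*\omega\big)\leq\Av_{\mathcal S}\big(\cosh^{-2}(\sigma_c\circ I)\big)\leq\Av_{\mathcal S}(1)=d.$$
Therefore $T^{-1}(P_c)\subset I^{-1}(P_c)$ for almost every $c$.

If $T(x)\neq I(x)$ for some $x$, we can choose such a $c$ with $\sigma_c(T(x))<0<\sigma_c(I(x))$, since this is a nonempty open condition. In the component of $\hat M$ containing $x$, the half-space $\{\sigma_c\circ I>0\}$ is connected and $s_c$ does not vanish on it. But $s_c$ is negative at $x$ and positive deep inside the half-space. This contradiction shows that $T=I$.\qed

\appendix

\section{Auxiliary Results}

\subsection{A Milnor--Wood inequality}
Fix $\tau>0$. On $\Sigma_c^h$, write the complete conformal metric of curvature $-1$ as $e^{2w}g$, so that
\begin{equation}\label{liouville}
\Delta w=K+e^{2w}.
\end{equation}
Set $w=-\infty$ on the other components of $\Sigma_c$.

\begin{prop}\label{milnor.wood}
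The set $\bS^h$ is Borel, the map $T_c:\Sigma_c^h\to P_c$ has degree $d$ for every $c\in\C_\tau$, and $\Av_{\bS^h}(-K)\geq d$.
\end{prop}
\begin{proof}
\emph{Bounds on $w$.} By uniformly bounded geometry, each point of $\Sigma_c^h$ is the center of a conformally embedded unit disc $\mathbb D$ on which $g=e^{2u}|dz|^2$ with $|u(0)|+|\nabla u(0)|\leq C$. Lift this embedding to the universal cover of the component. We get an injective holomorphic map $F:\mathbb D\to\mathbb D$, which we normalize by $F(0)=0$, and
$$e^{w+u}=\frac{2|F'|}{1-|F|^2}.$$
The Schwarz lemma gives $|F'(0)|\leq1$, and Bieberbach's inequality gives $|F''(0)|\leq4|F'(0)|$. Hence $w\leq C$ and $|\nabla w|\leq C$ on $\bS^h$.

Suppose that $(c_j,x_j)\to(c,x)$ in $\bS$ and that $w(c_j,x_j)$ has a finite limit. By these bounds, a subsequence of the functions $w(c_j,\cdot)$ converges to a solution $\tilde w$ of \eqref{liouville} on the component of $\Sigma_c$ through $x$. By the Ahlfors--Schwarz lemma, that component is covered by the disc and $\tilde w\leq w$. So $w$ is upper semicontinuous, and $\bS^h=\{w>-\infty\}$ is Borel. From \eqref{liouville} and \eqref{stokes} we obtain
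\begin{equation}\label{gauss.bonnet}
\Av_{\bS^h}(-K)=\Av_{\bS^h}(e^{2w}).
\end{equation}

\emph{The degree.} By Lemma \ref{degree}(i), it is enough to show that $T_c$ has degree zero on each component $S$ not covered by the disc. Such an $S$ is closed, or conformal to the plane or the punctured plane. It thus carries compactly supported functions $\phi_j$, eventually equal to one on every compact set, with $\int_S|\nabla\phi_j|^2\to0$.

In polar coordinates $(r,\vartheta)$ on $P_c$, let $\theta$ be a smooth $1$-form equal to $\dd\vartheta/2\pi$ for $r\geq1$. Then $\dd\theta$ has compact support and integral one, and $|\theta|\leq Ce^{-r}$. The preimage in $\Sigma_c$ of any unit disc of $P_c$ has uniformly bounded area, so $T_c^*\theta\in L^2(S)$. The degree of $T_c$ on $S$ is
$$\lim_{j\to\infty}\int_S\phi_j\,T_c^*\dd\theta=-\lim_{j\to\infty}\int_S\dd\phi_j\wedge T_c^*\theta=0.$$

\emph{The inequality.} Let $\mathcal U$ be the set of pairs $(c,\varphi)$, where $\varphi$ is an orientation-preserving locally isometric covering from $\H^2$ onto a component of $(\Sigma_c^h,e^{2w}g)$. For each $c$ these maps form the unit tangent bundle of $\Sigma_c^h$. Give $\mathcal U$ the measure obtained by integrating against $\lambda$ the Liouville measures, normalized so that the circle fibers have mass one. This measure is preserved by $\Gamma$ and by the commuting action of ${\rm PSL}(2,\R)$ by precomposition. Hence $\mathcal U/\Gamma$ carries a finite ${\rm PSL}(2,\R)$-invariant measure $\mathbf m$. For every $p\in\H^2$ and every invariant function $\phi$ on $\bS^h$ for which the right side converges,
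\begin{equation}\label{smear}
\int\phi(c,\varphi(p))\,d\mathbf m=\Av_{\bS^h}(\phi\,e^{2w}).
\end{equation}

Fix a compact geodesic triangle $\triangle\subset\H^2$ and set $F=T_c\circ\varphi:\H^2\to P_c$. By \eqref{smear} and Lemma \ref{degree}(ii),
\begin{equation}\label{triangle}
\int\Big(\int_\triangle F^*\omega\Big)d\mathbf m=\area(\triangle)\Av_{\bS^h}(T_c^*\omega)=d\area(\triangle).
\end{equation}
For an oriented side $e$ of $\triangle$, let $a(e)$ be the signed area enclosed by the curve $F(e)$ and the geodesic segment joining its endpoints. Then $\int_\triangle F^*\omega-\sum_ea(e)$ is the signed area of a geodesic triangle in $P_c$, so it is at most $\pi$.

In polar coordinates centered at the initial point of $F(e)$, the primitive $(\cosh r-1)\dd\vartheta$ of $\omega$ vanishes along that segment and has norm at most one. Hence $|a(e)|\leq{\rm length}(F(e))$. By \eqref{smear},
$$\int|a(e)|\,d\mathbf m\leq\kappa\,{\rm length}(e)\Av_{\bS^h}(e^w)<\infty.$$
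The half-turn about the midpoint of $e$ preserves $\mathbf m$ and changes the sign of $a(e)$, so $\int a(e)\,d\mathbf m=0$. Thus \eqref{triangle} gives
$$d\area(\triangle)\leq\pi\,\mathbf m(\mathcal U/\Gamma)=\pi\Av_{\bS^h}(e^{2w}).$$
Let $\area(\triangle)\to\pi$ and use \eqref{gauss.bonnet}.
\end{proof}

\subsection{A linear isoperimetric inequality}

\begin{lemm}\label{isoperimetric}
There are a constant $C_0$ and smooth vector fields $Z_D$ on $\hat M$, depending continuously and equivariantly on $D\in\mathcal D$, with $\operatorname{div}Z_D=1$ and $|Z_D|\leq C_0$. Moreover, every family with $\mathbf V(f)<\infty$ satisfies
$$\mathbf V(f)\leq C_0\big(\mathbf A(f)+\mathbf A(z)\big),\qquad\text{where }\mathbf A(z)<\infty.$$
\end{lemm}
\begin{proof}
Let $\pm k$ be the principal curvatures of $D$. In normal coordinates $(y,s)\in D\times\R$, the hyperbolic volume form is $J\,\dd s\wedge dA_D$, where $J=\cosh^2s-k(y)^2\sinh^2s$ lies between $\frac34\cosh^2s$ and $\cosh^2s$. It has the primitive $\theta_D=(\int_0^sJ)\,dA_D$, whose norm $|\int_0^sJ|/J$ is at most $4/3$.

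Since $M$ is connected and $d\neq0$, there are a constant $a$ and a smooth $2$-form $\beta$ on $M$ with $dV_g=a\,T^*dV_{h_0}+\dd\beta$. Define $Z_D$ by
$$\iota_{Z_D}dV_g=a\,T^*\theta_D+\beta.$$
It has the stated properties.

Now let $u_c=|f_c-z_c|$. We may assume $\mathbf A(f)<\infty$. Integration by parts gives
$$\int\chi u_c\,dV\leq C_0\int\chi\,|Du_c|-\int u_c\,\dd\chi(Z_c)\,dV.$$
We have $|Du_c|\leq|Df_c|+|Dz_c|$, and by \eqref{transport} the last term integrates to zero over $\C$. Finally, $\mathbf A(z)$ is finite because $\nabla z_c$ is bounded and supported in $\{|s_c|\leq1\}$.
\end{proof}

\end{document}
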